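\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{lemma}{Lemma}[section]

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\g}{\mathfrak g}
\newcommand{\calA}{\mathcal A}
\newcommand{\calB}{\mathcal B}
\newcommand{\calE}{\mathcal E}
\newcommand{\calP}{\mathcal P}
\newcommand{\calQ}{\mathcal Q}
\newcommand{\calT}{\mathcal T}
\newcommand{\ML}{\mathcal{ML}}
\newcommand{\eps}{\varepsilon}
\newcommand{\PGL}{\mathrm{PGL}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\Hol}{Hol}
\DeclareMathOperator{\Op}{Op}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}

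\title[Simultaneous uniformization of opers]{Simultaneous uniformization of opers and density of branching}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We attach a relative entropy to two opers with the same monodromy on oppositely oriented closed Riemann surfaces. Following a strategy of Deruelle--Schulze \cite{DS}, we compute its differential with respect to the data at infinity, and we prove that it is proper. For every complex simple group, the space of such pairs is consequently a complete branched covering of a product of two Teichm\"uller spaces. This extends theorems of Bers \cite{Bers} and Baba \cite{Baba} to arbitrary rank. We also decide whether the covering is branched, which was open already in rank one: its branch values are dense.
\end{abstract}

\maketitle

\section{Introduction}

Let $\Sigma$ be a closed oriented surface of genus $g\geq2$, with Teichm\"uller space $\calT$, and let $\calT^-$ be the Teichm\"uller space for the opposite orientation. Let $G$ be a complex simple group of adjoint type and let $\Op(X)$ be the affine space of $G$-opers on a Riemann surface $X$. For $G=\PGL_2(\C)$ these are the projective structures on $X$, and for $G=\PGL_m(\C)$ they are linear differential equations of order $m$. Our subject is the equation
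\begin{equation}\label{eq:main}
\Hol(D)=\Hol(D'),\qquad D\in\Op(X),\quad D'\in\Op(Y),
\end{equation}
where $(X,Y)\in\calT\times\calT^-$ and $\Hol$ denotes the conjugacy class of the monodromy. Its solutions form a complex analytic space $\calB_G$ with a boundary map
$$\Pi:\calB_G\to\calT\times\calT^-,\qquad (D,D')\mapsto(X,Y).$$

A quasi-Fuchsian manifold with conformal boundary $X\sqcup Y$ gives a solution for $\PGL_2(\C)$. The simultaneous uniformization theorem of Bers \cite{Bers} says that $\Pi$ is bijective on the set of these solutions. There are many others, and their monodromy need not be discrete. Baba \cite{Baba} proved that for $\PGL_2(\C)$ the whole map $\Pi$ is a complete local branched covering. Two questions remain. Does this hold in higher rank? And is the covering branched at all? If it were not, Bers' theorem would hold verbatim on every component of $\calB_G$.

We approach both questions through an idea from mean curvature flow. Deruelle and Schulze \cite{DS} observed that two expanders with the same asymptotic cone have a finite relative entropy, although neither has a finite entropy. They identified its derivative with respect to the cone as a trace at infinity and deduced generic uniqueness in the manner of White \cite{White}.

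An oper determines an equivariant surface in a symmetric space. The volume enclosed by one such surface has no meaning, but for a solution of \eqref{eq:main} the volume between the two surfaces does. We define the relative entropy of a solution by
\begin{equation}\label{eq:entropy}
\calE(D,D'):=\tfrac12\|a\|^2+\tfrac12\|a'\|^2+\Vol ,
\end{equation}
where $\Vol$ is this signed volume and $a,a'$ are the differences between $D,D'$ and the Fuchsian opers of $X,Y$. This functional answers both questions.

\begin{theorem}[Simultaneous uniformization: informal statement]\label{thm:intro}
For every $G$, the map $\Pi$ has discrete fibres and is locally a finite branched covering. It is complete, in the sense that every path of finite length lifts from every initial point.

The branch values of $\Pi$ form a dense set of first category in $\calT\times\calT^-$. In particular, $\Hol(\Op(X))$ and $\Hol(\Op(Y))$ fail to be transverse for a dense set of pairs $(X,Y)$.
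\end{theorem}

The precise statements are Theorem \ref{thm:cover}, Corollary \ref{cor:generic} and Theorem \ref{thm:dense}. The first assertion is Baba's when $G=\PGL_2(\C)$. The density is, to our knowledge, new for every $G$. Baba also treats two distinct surfaces with the same orientation. We do not, because $\calE$ then loses the sign which makes it proper.

Earlier work on the intersection in higher rank concerns the diagonal $Y=\overline X$, where every oper with real monodromy gives a solution. Etingof, Frenkel and Kazhdan \cite{EFK} conjectured that real opers form a discrete set. This follows in rank one from a transversality theorem of Faltings \cite{Faltings}, and it was proved for $\mathrm{SL}_m$ by Dimakis and Wentworth \cite{DW}. The purpose of Theorem \ref{thm:intro} is to leave the diagonal, where no real structure is available. It shows that discreteness persists, whereas transversality fails arbitrarily close to every point of the diagonal. The holonomy map of $G$-opers over Teichm\"uller space was studied by Sanders \cite{Sanders}. For a different extension of Bers' theory, through complex harmonic maps, see El Emam--Sagman \cite{ES}.

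The proof has three steps. First, as in \cite{DS}, the differential of $\calE$ sees only the variation of the data at infinity. The role of the trace at infinity is played by the quadratic differentials of the two opers. For quasi-Fuchsian manifolds this is the variational formula for the renormalized volume of Takhtajan--Teo \cite{TT} and Krasnov--Schlenker \cite{KS}.

Second, $\calE$ is asymptotic to half the total area of the two spectral curves. This step has no counterpart in \cite{DS}. It rests on the boundedness of the Borel class, due to Goncharov \cite{Gon} and Bucher--Burger--Iozzi \cite{BBI}. It follows that the components of a fibre of $\Pi$ are bounded, hence points. This last reduction is also Baba's, and the idea of opposing isotropy to positivity at infinity comes from Dumas' work on skinning maps \cite{Du15}.

Third, the two formulas combine to a Harnack inequality along the sheets of $\Pi$. It gives completeness. It also shows that over a ball without branch values the rescaled sheets form a normal family. We construct a sequence of sheets whose limit would contradict the known singularity of the $L^1$ norm at a quadratic differential with a double zero.

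Section \ref{sec:prelim} collects the facts on opers and estimates the volume between two metrics on a flat bundle; its main result is Proposition \ref{prop:volume}. In Section \ref{sec:entropy} we compute the differential and the asymptotics of $\calE$. Section \ref{sec:cover} contains the covering theorem and a generic uniqueness statement, and Section \ref{sec:dense} the density of branch values. Appendices \ref{app:graft} and \ref{app:norm} contain what we need on grafting and on quadratic differentials.

\section{Preliminaries}\label{sec:prelim}

\subsection{Opers}
Let $\g$ be the Lie algebra of $G$ and $n=\dim\g$. Traces, norms and eigenvalues are taken in the adjoint representation. Fix a principal triple
$$[x,e]=e,\qquad [x,f]=-f,\qquad [e,f]=2x,$$
and a Hermitian product on $\g$, invariant under a compact real form, with $x^*=x$ and $f^*=e$. Put $\kappa:=\tr(ef)>0$. Let $\g_k$ be the $k$-eigenspace of $x$. Let $e_1=e,e_2,\dots,e_r$ be a basis of the centralizer of $e$ with $e_j\in\g_{m_j}$, so that $m_1=1$ and $m_j>1$ for $j>1$.

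On a Riemann surface $X$ of genus $g$ with canonical bundle $K$, consider the graded bundle $E=\bigoplus_k\g_k\otimes K^k$. The element $f$ defines an $\mathrm{End}(E)$-valued $(1,0)$-form $\Phi_0$ of degree $-1$. A conformal metric of constant curvature induces a metric $k_X$ on $E$ and a unitary connection $\nabla$ which preserves the grading. We normalize the curvature so that $\nabla+\Phi_0+\Phi_0^*$ is flat. The adjoint connections of the $G$-opers on $X$ are
\begin{equation}\label{eq:oper}
D_q=\nabla+\Phi_0+\Phi_0^*+a_q,\qquad a_q=\sum_jq_je_j,\qquad q_j\in H^0(X,K^{m_j+1}),
\end{equation}
and $q$ is an affine coordinate on $\Op(X)$; see \cite{BD,DFK}. For $\PGL_2(\C)$, the differential $-2q_1$ is the Schwarzian of the projective structure relative to the Fuchsian one.

We use the following facts from \cite{BD,Sanders}. The spaces $\Op(X)$ form a holomorphic affine bundle of rank $(g-1)n$ over $\calT$. The coordinate $q$ is smooth on this bundle, and it becomes holomorphic after adding to $q_1$ a suitable quadratic differential depending smoothly on $X$ alone. The monodromy of an oper is irreducible and has trivial centralizer. Conjugation acts freely and properly on such representations, the quotient is a complex manifold of dimension $(2g-2)n$, and $\Hol$ is holomorphic.

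Thus $\calB_G$ is a closed analytic subset of the product of the two bundles, and
\begin{equation}\label{eq:dim}
\dim_b\calB_G\geq6g-6\qquad\text{for all }b\in\calB_G.
\end{equation}
For each solution there is a unique isomorphism of the two flat $G$-bundles. We write $\Xi:(E,D)\to(E',D')$ for the induced isomorphism. It depends continuously on the solution, and smoothly along smooth families of solutions.

We represent the points of $\calT$ and $\calT^-$ by smooth families of complex structures on $\Sigma$, fixed once and for all. When $X$ varies, we identify the bundles $K$ by unitary isomorphisms. Then $E$, its grading and $k_X$ do not vary.

Let $\psi=M\,dw$, where $w=w_1+iw_2$, be an endomorphism-valued $(1,0)$-form, and let $h$ be a metric. We set
$$\|\psi\|_h^2:=\int_X\tr(M^*M)\,dw_1dw_2,\qquad \calA(\psi):=\int_X\sum_j|\lambda_j(M)|^2\,dw_1dw_2,$$
where $\lambda_j(M)$ are the eigenvalues. Put $\Phi_q:=\Phi_0+a_q$ and $\calA(q):=\calA(\Phi_q)$. For $R>0$ let $R\cdot q:=(R^{m_j+1}q_j)_j$. Then
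\begin{equation}\label{eq:scale}
R^{-x}\circ D_{R\cdot q}\circ R^{x}=\nabla+R\,\Phi_q+R^{-1}\Phi_0^*,\qquad \calA(R\cdot q)=R^2\calA(q).
\end{equation}
By Kostant \cite{Kostant}, $f+\sum c_je_j$ is nilpotent only if all $c_j$ vanish. Hence the continuous function $\calA$ is positive for $q\ne0$. By \eqref{eq:scale} it is proper over compact subsets of $\calT$. Finally, $\tr\Phi_q^2=2\kappa q_1$ gives
\begin{equation}\label{eq:q1}
2\kappa\|q_1\|\leq\calA(q),\qquad\text{with equality for }\PGL_2(\C),
\end{equation}
where the norm of a quadratic differential is always its $L^1$ norm.

\subsection{The volume between two metrics}
Let $D$ be a flat connection and $h$ a Hermitian metric on a complex vector bundle of rank $n$ over $\Sigma$. The superscripts $H$ and $S$ denote Hermitian and skew-Hermitian parts. Write $D=D^h+\Psi$ with $D^h$ unitary and $\Psi$ Hermitian. The Hermitian part of the flatness equation is $D^h\Psi=0$, so $D\Psi=2\Psi\wedge\Psi$. For a smooth family $(D_t,h_t)$ of such pairs, define
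\begin{equation}\label{eq:theta}
\theta(D_t,h_t):=\im\int_\Sigma\tr\big(\Psi\wedge\dot D-2\,\Psi\wedge\Psi\,s\big),\qquad s:=\tfrac12h^{-1}\dot h.
\end{equation}

\begin{lemma}\label{lem:theta}
\begin{enumerate}
\item The quantity $\theta$ is unchanged when $(D_t,h_t)$ is pulled back by a smooth family of bundle isomorphisms.
\item The number $\Vol_D(h_0,h_1):=\int_0^1\theta(D,h_t)\,dt$ does not depend on the path of metrics from $h_0$ to $h_1$. For smooth families,
$$\frac d{dt}\Vol_{D_t}(h_{0,t},h_{1,t})=\theta(D_t,h_{1,t})-\theta(D_t,h_{0,t}).$$
\end{enumerate}
\end{lemma}

\begin{proof}
Pulling back adds a term $(D\xi,\xi^H)$ to $(\dot D,s)$, where $\xi$ is an endomorphism. Since $\Psi\wedge\Psi$ is skew-Hermitian, Stokes' theorem gives
$$\im\int\tr(\Psi\wedge D\xi)=2\im\int\tr(\Psi\wedge\Psi\,\xi)=2\im\int\tr(\Psi\wedge\Psi\,\xi^H).$$
This proves (1).

On a two-parameter family, regard $\theta$ as a $1$-form and put $a=\partial_1D$, $b=\partial_2D$. We claim that
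\begin{equation}\label{eq:dtheta}
d\theta(\partial_1,\partial_2)=\im\int\tr(a\wedge b).
\end{equation}
The forms $a,b$ are $D$-closed, and pulling back changes them by $D$-exact forms. So both sides are invariant, and we may assume that $h$ is constant. The left side is then
$$\im\int\tr(a^H\wedge b-b^H\wedge a)=\im\int\tr(a^H\wedge b^S+a^S\wedge b^H),$$
which equals the right side. In particular $\theta$ is closed on every family in which $D$ depends on at most one of the two parameters. This implies (2).
\end{proof}

We will use the following identity twice. Suppose that $h$ is fixed, that each $\psi_t$ has type $(1,0)$ for a complex structure inducing the orientation of $\Sigma$, and that $\tr(\psi\wedge\dot\psi)=0$. Then
\begin{equation}\label{eq:norm}
\im\int\tr(\psi^H\wedge\dot\psi)=\frac14\frac d{dt}\im\int\tr(\psi^*\wedge\psi)=\frac12\frac d{dt}\|\psi\|_h^2.
\end{equation}

Let $\calP$ be the symmetric space of Hermitian products on $\C^n$ up to scale. In a local flat frame, $h$ defines a map $u$ to $\calP$, and $\Psi=-\frac12h^{-1}dh$. In particular $|du|\leq C|\Psi|$. When $D$ is fixed, the integrand of \eqref{eq:theta} is $\iota_{\partial_t}u^*\omega$, where
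$$\omega:=-\tfrac1{12}\im\tr(h^{-1}dh)^3.$$
The form $\omega$ spans the invariant $3$-forms on $\calP$, and complex conjugation reverses its sign.

We need a formula for $\Vol$ which is insensitive to the distance between the two metrics. The input is the following theorem \cite{Gon}, \cite[Theorem 2 and Section 2]{BBI}. \emph{There is a bounded, alternating, $\mathrm{GL}_n(\C)$-invariant Borel cocycle $B$ on quadruples of complete flags in $\C^n$ which represents a generator of the continuous cohomology group $H^3_c(\PGL_n(\C),\R)$.}

Extend $B$ multilinearly to the Banach space of real $L^1$ densities on the flag manifold. For densities $\xi_1,\xi_2,\xi_3$ of mass zero put
$$\widehat B(\xi_1,\xi_2,\xi_3):=B(\xi_0,\xi_1,\xi_2,\xi_3),$$
where $\xi_0$ has mass one. By the cocycle identity this does not depend on $\xi_0$. So $\widehat B$ is a bounded invariant $3$-form with constant coefficients on the affine space of densities of mass one. In particular it is closed.

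For $u\in\calP$ let $\nu(u)$ be the probability density invariant under the unitary group of $u$. The map $\nu$ is smooth and equivariant, so $|d\nu|\leq C$. The smooth cocycle $B(\nu(u_0),\dots,\nu(u_3))$ represents the same class as $B$. The van Est isomorphism is given by differentiation along the diagonal \cite{Gui}, so $\nu^*\widehat B$ is a nonzero multiple of $\omega$. After rescaling $B$ and taking its odd part under conjugation, we may assume that
\begin{equation}\label{eq:B}
\nu^*\widehat B=\omega,\qquad\text{and conjugation reverses the sign of }\widehat B.
\end{equation}

For maps $\nu_0,\nu_1$ from a manifold to the probability densities, put $\nu_t=(1-t)\nu_0+t\nu_1$ and define the $2$-form
$$[\nu_0,\nu_1](v,v'):=\int_0^1\widehat B\big(\nu_1-\nu_0,d\nu_t(v),d\nu_t(v')\big)\,dt.$$
Since $\|\nu_1-\nu_0\|_{L^1}\leq2$, we have
\begin{equation}\label{eq:bracket}
\big|[\nu_0,\nu_1]\big|\leq C\big(|d\nu_0|+|d\nu_1|\big)^2.
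\end{equation}

\begin{lemma}\label{lem:linear}
If $u_0,u_1$ represent $h_0,h_1$ in local flat frames, then
$$\Vol_D(h_0,h_1)=\int_\Sigma[\nu\circ u_0,\nu\circ u_1].$$
\end{lemma}

\begin{proof}
On $\calP\times\calP$ let $u_t$ be the geodesic from $u_0$ to $u_1$. It suffices to prove that the $2$-forms $\int_0^1\iota_{\partial_t}u^*\omega\,dt$ and $[\nu(u_0),\nu(u_1)]$ agree.

Join the path $\nu(u_t)$ to the path $(1-t)\nu(u_0)+t\nu(u_1)$ by the linear homotopy, which fixes the end points. Integrating the pull-back of $\widehat B$ over the square of parameters gives a $1$-form $\zeta$ on $\calP\times\calP$. By Stokes' theorem and \eqref{eq:B}, the two $2$-forms differ by $\pm d\zeta$. Moreover $\zeta$ is invariant, and it is odd under conjugation.

Every pair $(u_0,u_1)$ is equivalent to a pair of diagonal matrices. Such a pair is fixed by the diagonal unitary group, so $\zeta$ vanishes on the off-diagonal directions. Conjugation fixes the pair and the diagonal directions, so $\zeta$ vanishes on these as well. Thus $\zeta=0$.
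\end{proof}

\subsection{Estimates for the volume}
For connections of size $R$, inequality \eqref{eq:bracket} bounds the volume by $CR^2$. The next proposition makes the constant arbitrarily small.

\begin{proposition}\label{prop:volume}
For $l=1,2$ let $E_l$ be a bundle of rank $n$ over $\Sigma$ with a connection $\nabla_l$. Let $\psi_l$ be a smooth $\mathrm{End}(E_l)$-valued form of type $(1,0)$ for some complex structure on $\Sigma$, of either orientation. For every $\eps>0$ there are metrics $k_l$ on $E_l$ with
$$\big|\,\|\psi_l\|^2_{k_l}-\calA(\psi_l)\big|\leq\eps$$
and the following property. Let $R_i\to\infty$, let $D_{l,i}=\nabla_l+R_i\psi_{l,i}$ be flat connections with $\psi_{l,i}\to\psi_l$ uniformly, and let $\Xi_i:(E_1,D_{1,i})\to(E_2,D_{2,i})$ be isomorphisms. Then
$$\limsup_{i\to\infty}R_i^{-2}\big|\Vol_{D_{1,i}}(k_1,\Xi_i^*k_2)\big|\leq\eps.$$
\end{proposition}

\begin{proof}
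Fix background metrics on $\Sigma$ and on $E_l$. We use parameters $\eta,\delta\in(0,1)$ and $L>1$. The constants $C$ do not depend on them.

\emph{Choice of the metrics.} Every matrix is conjugate to matrices arbitrarily close to a diagonal one. So near each point $E_l$ has a frame in which $\psi_l$ is within $\delta$ of a form with diagonal values. Using a fine triangulation, choose finitely many disjoint closed discs $\Delta$ whose union has complement of area less than $\eta$. We require that a neighborhood of each disc carries such frames, as well as a $2$-bi-Lipschitz chart.

Let $k_l$ make these frames orthonormal on the discs. Let it be the background metric outside slightly larger disjoint discs, and a convex combination of the two in between. The operator norm of an endomorphism for a convex combination of two metrics is at most the larger of its two operator norms. Hence $|\psi_l|_{k_l}\leq C$ everywhere. Continuity of eigenvalues then gives the first assertion when $\eta$ and $\delta$ are small.

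\emph{Mollification.} Write $R=R_i$ and let $i$ be large. In a local flat frame of $D_{1,i}$, let $u_1,u_2$ represent $k_1,\Xi_i^*k_2$, and put $\nu_l=\nu\circ u_l$. Then $|d\nu_l|\leq CR$.

Choose a smooth function $0\leq\chi\leq1$, supported in the interiors of the discs and equal to $1$ on an open set whose complement has area less than $2\eta$. In the chart of each disc let $j$ be a standard mollifier of radius $L/R$, and set
$$\tilde\nu_l:=(1-\chi)\nu_l+\chi\,(j*\nu_l).$$
These are probability densities. For large $i$ we have $|d\tilde\nu_l|\leq CR$. On the open set where $\chi=1$ we can put the derivative on $j$, which gives $|d\tilde\nu_l|\leq CR/L$.

Since $\tilde\nu_l=\nu_l$ near $\partial\Delta$, Stokes' theorem for the bilinear interpolation of the four maps gives
\begin{equation}\label{eq:three}
\int_\Delta[\nu_1,\nu_2]=\int_\Delta\Big([\nu_1,\tilde\nu_1]+[\tilde\nu_1,\tilde\nu_2]-[\nu_2,\tilde\nu_2]\Big).
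\end{equation}
By \eqref{eq:bracket}, the middle terms and the complement of the discs together contribute at most $C(L^{-2}+\eta)R^2$ to the integral in Lemma \ref{lem:linear}.

\emph{The outer terms.} The form $[\nu_l,\tilde\nu_l]$ vanishes off the support of $\chi$ and does not depend on the flat frame. Consider points $y_i\to y$ in this support, and rescale the chart by $R_i$ around $y_i$. In the orthonormal frame chosen above, the connection forms of $D_{l,i}$ converge locally uniformly to the constant form $M=\psi_l(y):\R^2\to\mathrm{End}(\C^n)$.

Take the flat frame which agrees with the orthonormal one at $y_i$. Then $u_l$ converges in $C^1_{\rm loc}$ to
$$u_M(v)=\big(e^{-M(v)}\big)^*e^{-M(v)},$$
and the rescaled function $\chi$ converges in $C^1_{\rm loc}$ to the constant $c=\chi(y)$. So the coefficient of $R_i^{-2}[\nu_l,\tilde\nu_l]$ at $y_i$ converges to the coefficient $F_L(M,c)$ at the origin of
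$$\big[\,\nu\circ u_M,\ (1-c)\,\nu\circ u_M+c\,j_L*(\nu\circ u_M)\,\big],$$
where $j_L$ has radius $L$. The function $F_L$ is defined and continuous for all linear maps $M$ and all $c\in[0,1]$.

If $M$ has diagonal values, then $u_M$ is fixed by conjugation. So are all the densities occurring in $F_L(M,c)$, and \eqref{eq:B} gives $F_L(M,c)=0$. Our $M$ has norm at most $C$ and lies within $2\delta$ of such a map. Hence $|F_L(M,c)|\leq\tau_L(\delta)$, where $\tau_L(\delta)\to0$ as $\delta\to0$ for fixed $L$.

Altogether the upper limit is at most $C(L^{-2}+\eta+\tau_L(\delta))$. We choose first $L$ and $\eta$, and then $\delta$.
\end{proof}

\section{Renormalization of the volume}\label{sec:entropy}

Let $b\in\calB_G$ consist of the opers $D_q$ on $X$ and $D_{q'}$ on $Y$. The precise form of \eqref{eq:entropy} is
$$\calE(b):=\tfrac12\|a_q\|_{k_X}^2+\tfrac12\|a_{q'}\|_{k_Y}^2+\Vol_{D_q}(k_X,\Xi^*k_Y).$$
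This function is continuous on $\calB_G$ and smooth along smooth families. We put $\calA(b):=\calA(q)+\calA(q')$.

The Beltrami differential $\mu$ of a path of complex structures is normalized so that the $(1,0)$-forms at time $t$ are the multiples of $dw+t\mu\,d\bar w+o(t)$. For a quadratic differential $\varphi$ we write $\langle\varphi,\mu\rangle=\int\varphi\mu\,dw_1dw_2$.

\begin{theorem}\label{thm:variation}
Along a smooth path in $\calB_G$, let $\mu,\mu'$ be the Beltrami differentials of the variations of $X,Y$. Then
\begin{equation}\label{eq:variation}
\frac d{dt}\calE=2\kappa\re\big(\langle q_1,\mu\rangle+\langle q_1',\mu'\rangle\big).
\end{equation}
\end{theorem}

\begin{proof}
We compute $\theta(D_q,k_X)$. With our identifications the metric is constant. Writing $a=a_q$, we have
$$\Psi=\Phi_0+\Phi_0^*+a^H,\qquad \dot D=\dot\nabla+(\dot\Phi_0+\dot\Phi_0^*)+\dot a.$$
The term $\dot\nabla$ has degree $0$ and $\Psi$ has no component of degree $0$, so $\tr(\Psi\wedge\dot\nabla)=0$. The term $\dot\Phi_0+\dot\Phi_0^*$ is Hermitian, so its pairing with $\Psi$ is real. For degree reasons $\tr(\Phi_0^*\wedge\dot a)=\tr(a\wedge\dot a)=0$.

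The forms $\Phi_0$ and $a$ have type $(1,0)$ at all times, so $\tr(\Phi_0\wedge a)=0$. Differentiating this identity gives
$$\tr(\Phi_0\wedge\dot a)=\tr(a\wedge\dot\Phi_0)=\kappa\,q_1\mu\,dw\wedge d\bar w.$$
Together with \eqref{eq:norm} we obtain
\begin{equation}\label{eq:thetaoper}
\theta(D_q,k_X)=\frac12\frac d{dt}\|a_q\|_{k_X}^2-2\kappa\re\langle q_1,\mu\rangle.
\end{equation}
Since $Y$ has the opposite orientation, $\theta(D_{q'},k_Y)$ is the negative of the corresponding expression. By Lemma \ref{lem:theta}, the derivative of the volume term in $\calE$ is $\theta(D_{q'},k_Y)-\theta(D_q,k_X)$. This proves \eqref{eq:variation}.
\end{proof}

The three terms of $\calE$ can be much larger than their sum. The next lemma accounts for the cancellation.

\begin{lemma}\label{lem:end}
Let $k$ be a metric on $E$ and put $h_R:=k(R^{-x}\cdot,R^{-x}\cdot)$. Then, as $R\to\infty$,
$$\tfrac12\|a_{R\cdot q}\|_{k_X}^2+\Vol_{D_{R\cdot q}}(k_X,h_R)=\tfrac12R^2\|\Phi_q\|_k^2+O(R),$$
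locally uniformly in $X\in\calT$ and $q$. Over $\calT^-$ the same holds with $-\Vol$ in place of $\Vol$.
\end{lemma}

\begin{proof}
Keep $X$ fixed and let $F(D_p,h):=\frac12\|a_p\|^2_{k_X}+\Vol_{D_p}(k_X,h)$. By Lemma \ref{lem:theta} and \eqref{eq:thetaoper}, the derivative of $F$ along any path of opers and metrics is $\theta$. We start at $(D_0,k)$, where $F=O(1)$. We follow first $(D_0,h_\rho)$ for $1\leq\rho\leq R$, and then $(D_{R\cdot(tq)},h_R)$ for $0\leq t\leq1$.

Pull back by $\rho^x$ on the first path and by $R^x$ on the second. The metric becomes $k$. By \eqref{eq:scale} the connection becomes $\nabla+\psi+\beta$, with
$$(\psi,\beta)=(\rho\,\Phi_0,\ \rho^{-1}\Phi_0^*)\qquad\text{and}\qquad(\psi,\beta)=(R\,\Phi_{tq},\ R^{-1}\Phi_0^*)$$
respectively. In both cases $\Psi=\psi^H+O(1)$, where the Hermitian part is taken for $k$. By \eqref{eq:norm}, $\theta$ is the derivative of $\frac12\|\psi\|_k^2$ up to an error. This error is $O(1)$ on the first path and $O(R)$ on the second. Integration gives the formula. Reversing the orientation changes the sign of $\Vol$.
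\end{proof}

\begin{theorem}\label{thm:asym}
For every compact set $Z\subset\calT\times\calT^-$ and every $\eps>0$ there is a constant $C$ such that
$$\big|\calE-\tfrac12\calA\big|\leq\eps\calA+C\qquad\text{on }\Pi^{-1}(Z).$$
In particular, $\calE$ is proper and bounded from below on $\Pi^{-1}(Z)$.
\end{theorem}

\begin{proof}
Since $\calA$ is proper on $\Pi^{-1}(Z)$ and $\calE$ is continuous, it suffices to prove the following. If $b_i\in\Pi^{-1}(Z)$ and $R_i^2:=\calA(b_i)\to\infty$, then $R_i^{-2}\calE(b_i)\to\frac12$ along a subsequence.

Write the coordinates of the two opers as $R_i\cdot p_i$ and $R_i\cdot p_i'$. After passing to a subsequence, $\Pi(b_i)$, $p_i$ and $p_i'$ converge, and the limits satisfy $\calA(p)+\calA(p')=1$. Given $\eps>0$, let $k_1,k_2$ be the metrics which Proposition \ref{prop:volume} provides for $\Phi_p,\Phi_{p'}$. Let $h_{1,i},h_{2,i}$ be the corresponding metrics of Lemma \ref{lem:end} for $R=R_i$.

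By Lemma \ref{lem:theta} the volume is additive along a chain of metrics. Hence Lemma \ref{lem:end} gives
$$\calE(b_i)=\tfrac12R_i^2\big(\|\Phi_{p_i}\|_{k_1}^2+\|\Phi_{p_i'}\|^2_{k_2}\big)+\Vol(h_{1,i},\Xi_i^*h_{2,i})+O(R_i).$$
After pulling back both bundles by $R_i^x$, formula \eqref{eq:scale} shows that Proposition \ref{prop:volume} applies to the remaining volume. Therefore
$$\limsup_{i\to\infty}\big|R_i^{-2}\calE(b_i)-\tfrac12\big|\leq2\eps.$$
Since $\eps$ is arbitrary, the theorem follows.
\end{proof}

\begin{corollary}[Harnack inequality]\label{cor:harnack}
For every compact set $Z\subset\calT\times\calT^-$ there is a constant $C$ with the following property. Let $b_t$, $0\leq t\leq1$, be a continuous path in $\Pi^{-1}(Z)$ which is smooth outside a finite set of times. If $\Pi(b_t)$ has Teichm\"uller length $\Lambda$, then
$$1+\calA(b_1)\leq Ce^{C\Lambda}\big(1+\calA(b_0)\big).$$
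\end{corollary}

\begin{proof}
By Theorem \ref{thm:asym} there is a constant $C_0$ such that $\calE+C_0$ is comparable to $1+\calA$ on $\Pi^{-1}(Z)$. By \eqref{eq:variation} and \eqref{eq:q1}, $|\frac d{dt}\calE|$ is at most $\calA$ times the speed of $\Pi(b_t)$. It remains to integrate the derivative of $\log(\calE+C_0)$.
\end{proof}

\section{Simultaneous uniformization}\label{sec:cover}

\begin{theorem}\label{thm:cover}
Let $G$ be a complex simple group of adjoint type.
\begin{enumerate}
\item The fibres of $\Pi:\calB_G\to\calT\times\calT^-$ are closed and discrete. The space $\calB_G$ has pure dimension $6g-6$. Each of its points has a neighborhood on which $\Pi$ is a finite branched covering of an open set.
\item For every rectifiable path $c:[0,1]\to\calT\times\calT^-$ and every $b\in\Pi^{-1}(c(0))$ there is a continuous lift of $c$ starting at $b$.
\end{enumerate}
In particular, every connected component of $\calB_G$ maps onto $\calT\times\calT^-$.
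\end{theorem}

\begin{proof}
(1) A fibre is a closed analytic subset of the affine space $\Op(X)\times\Op(Y)$. Consider one of its irreducible components. By Theorem \ref{thm:variation}, $\calE$ is constant on the regular part, which is connected and dense. By Theorem \ref{thm:asym} the component is compact, so it is a point. Irreducible components are locally finite, so the fibre is discrete.

It follows that $\dim_b\calB_G\leq6g-6$ everywhere, and \eqref{eq:dim} gives equality. A holomorphic map with discrete fibres from a pure-dimensional space to a manifold of the same dimension is open and is locally a finite branched covering \cite{GR}.

(2) Assume first that $c$ is real analytic, and extend it holomorphically to a neighborhood of $[0,1]$ in $\C$. By (1), the analytic set $\{(s,b'):\Pi(b')=c(s)\}$ has dimension at least one at each point, and it has discrete fibres over $s$. So it is a curve, and $s$ is nonconstant on each branch. Puiseux parametrizations show that $c$ lifts for a short time from every point. They also show that every continuous lift is smooth outside a locally finite set of times.

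Take a maximal lift starting at $b$, and suppose that it is not defined on $[0,1]$. Then its domain is an interval $[0,T)$. By Corollary \ref{cor:harnack} it stays in a compact set. Its set of limit points as $t\to T$ is therefore nonempty and connected. This set lies in a fibre, so it is a point, and the lift extends to $T$. This is a contradiction.

A rectifiable path is a uniform limit of piecewise analytic paths of bounded length with the same initial point. By Corollary \ref{cor:harnack}, their lifts from $b$ stay in one compact set. These lifts are equicontinuous. Otherwise a sequence of subarcs would converge, in the Hausdorff sense, to a connected set of positive diameter inside one fibre. The Arzel\`a--Ascoli theorem now gives a lift of $c$.
\end{proof}

We call $b$ a \emph{branch point}, and $\Pi(b)$ a \emph{branch value}, if $\Pi$ is not injective on any neighborhood of $b$. By the implicit function theorem, $\Hol(\Op(X))$ and $\Hol(\Op(Y))$ are not transverse at a branch point. The argument of \cite{White,DS} gives the following generic statement.

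\begin{corollary}\label{cor:generic}
Outside a set of first category and measure zero, $(X,Y)$ is not a branch value, and any two solutions over $(X,Y)$ with the same value of $\calE$ have the same $q_1$ and the same $q_1'$. For $G=\PGL_2(\C)$ two such solutions coincide.
\end{corollary}

\begin{proof}
The set where the reduced space $\calB_G$ is singular or $d\Pi$ is not invertible is analytic of dimension less than $6g-6$. Its image is a countable union of compact null sets. The rest of $\calB_G$ is covered by countably many local holomorphic sections of $\Pi$. Let $\sigma,\tilde\sigma$ be two of them. On the open set where their differentials $(q_1,q_1')$ differ, $\calE\circ\sigma-\calE\circ\tilde\sigma$ is a submersion by \eqref{eq:variation}. Its zero set there is a real hypersurface. We discard these countably many hypersurfaces as well.
\end{proof}

\section{Density of branching}\label{sec:dense}

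\begin{theorem}\label{thm:dense}
For every $G$, the branch values of $\Pi$ are dense in $\calT\times\calT^-$.
\end{theorem}

\begin{proof}
The principal homomorphism $\PGL_2(\C)\to G$ induces a continuous injection $\calB_{\PGL_2(\C)}\to\calB_G$ which commutes with $\Pi$. It sends branch points to branch points. So we may assume that $G=\PGL_2(\C)$, and then $q,q'$ are quadratic differentials.

In this proof we write the points of $\calT^-$ as $\overline Y$ with $Y\in\calT$, and we use the notation of Appendix \ref{app:graft}. Suppose that a product $\Omega=U\times V$ of coordinate balls, centred at $o=(X_0,\overline{Y_0})$, contains no branch value. By Theorem \ref{thm:cover}, $\Pi$ is a local homeomorphism over $\Omega$, and all segments in $\Omega$ lift. By the monodromy theorem, $\Pi^{-1}(\Omega)$ is a disjoint union of open sheets, each the image of a section $\Omega\to\calB_G$. These sections are holomorphic, because they are continuous and their graphs are analytic.

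\emph{Step 1: A sequence of sheets.} By Lemma \ref{lem:norm} there is a quadratic differential $\varphi_0$ on $X_0$ with one double zero and all other zeros simple. After multiplication by a generic constant it has no vertical saddle connection. Let $\alpha$ and $\lambda$ be its horizontal and vertical foliations. Let $\psi_0$ be the differential on $Y_0$ with vertical foliation $\lambda$, and let $\beta$ be its horizontal foliation.

The complementary regions of the lamination $\lambda$ are ideal triangles and one ideal quadrilateral. Hence $\psi_0$ has at most one double zero, and its other zeros are simple.

Choose $R_i\to\infty$ and multicurves $M_i,N_i$ with weights in $2\pi\mathbb N$ such that $M_i/R_i\to\alpha$ and $N_i/R_i\to\beta$. Put $\Theta_i:=\gr_{N_i}\circ\gr_{M_i}^{-1}$. For $X\in\calT$ let $W=\gr_{M_i}^{-1}(X)$. The structures $\Gr_{M_i}W$ and $\Gr_{N_i}W$ have the same real monodromy. Conjugating the second one, we obtain a solution
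$$b_i(X):=\big(\Gr_{M_i}W,\ \overline{\Gr_{N_i}W}\big)\in\Pi^{-1}\big(X,\overline{\Theta_i(X)}\big),$$
which depends continuously on $X$.

By Lemma \ref{lem:graft}, $\Theta_i(X_i)\to Y_0$ whenever $X_i\to X_0$, and likewise $\Theta_i^{-1}(Y_0)\to X_0$. So $X_0$ has a connected neighborhood $U'$ such that $b_i(U')\subset\Pi^{-1}(\Omega)$ for all large $i$. This connected set lies in a single sheet. Let $\sigma_i:\Omega\to\calB_G$ be the corresponding section.

\emph{Step 2: The limit.} Put $S_i:=R_i^2+\calA(\sigma_i(o))$. By Corollary \ref{cor:harnack}, the two quadratic differentials of $\sigma_i$, divided by $S_i$, are locally uniformly bounded on $\Omega$. They are holomorphic up to terms which are locally $O(S_i^{-1})$. By Montel's theorem they converge locally uniformly, along a subsequence, to holomorphic families $\varphi,\psi$ of quadratic differentials over $\Omega$. We may also assume that $R_i^2/S_i\to4c$ for some $c\geq0$.

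Evaluating at the points $b_i(X_0)$ and $b_i(\Theta_i^{-1}(Y_0))$ and using \eqref{eq:dumas}, we find
$$\varphi(o)=c\,\varphi_0,\qquad\psi(o)=c\,\overline{\psi_0}.$$
The definition of $S_i$ and \eqref{eq:q1} give $1=4c+2\kappa c(\|\varphi_0\|+\|\psi_0\|)$. Hence $c>0$.

By Theorem \ref{thm:asym} and \eqref{eq:q1}, the functions $S_i^{-1}\calE\circ\sigma_i$ converge to $\kappa(\|\varphi\|+\|\psi\|)$. By Theorem \ref{thm:variation}, their differentials converge locally uniformly to the real part of the holomorphic $1$-form $2\kappa(\varphi,\psi)$ on $\Omega$. Therefore
\begin{equation}\label{eq:analytic}
\|\varphi\|+\|\psi\|\ \text{ is real analytic on }\Omega.
\end{equation}

\emph{Step 3: The double zero persists.} By Lemma \ref{lem:norm}, near $o$ we have
$$\|\varphi\|+\|\psi\|=A|t|^2\log\frac1{|t|}+A'|t'|^2\log\frac1{|t'|}+(\text{real analytic}).$$
Here $A,A'$ are positive and real analytic, and $t,t'$ are holomorphic and vanish at $o$. The function $t$ vanishes exactly where $\varphi$ has a double zero. The second term is absent if $\psi_0$ has only simple zeros.

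Suppose that $t$ does not vanish identically near $o$. Restrict to a real segment through $o$, with parameter $s$, on which $t\not\equiv0$. There the right side has the form $P(s)\log(1/|s|)+(\text{real analytic})$, with $P$ real analytic. The two terms contribute to $P$ with the same sign, so $P\not\equiv0$. This contradicts \eqref{eq:analytic}. Thus $\varphi$ has a double zero at every point of a neighborhood $\Omega'$ of $o$.

\emph{Step 4: The double zero splits.} Measured laminations whose complementary regions are all ideal triangles are dense in $\ML$. Choose such a lamination $\lambda_1$ close to $\lambda$. The pairs $(\alpha,\lambda_1)$ and $(\beta,\lambda_1)$ still fill. So they are the horizontal and vertical foliations of differentials $\varphi_1$ on $X_1$ and $\psi_1$ on $Y_1$. If $\lambda_1$ is close enough to $\lambda$, then $X_1\in U'$ and $(X_1,\overline{Y_1})\in\Omega'$.

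By Lemma \ref{lem:graft}, $\Theta_i(X_1)\to Y_1$. Evaluating at $b_i(X_1)$ and using \eqref{eq:dumas} once more gives
$$\varphi(X_1,\overline{Y_1})=c\,\varphi_1.$$
But $\varphi_1$ has vertical foliation $\lambda_1$, so all its zeros are simple. This contradicts Step 3.
\end{proof}

\appendix

\section{Limits of graftings}\label{app:graft}

We identify measured foliations with measured laminations, denote their space by $\ML$, and write $i(\cdot,\cdot)$ for the intersection number. Let $\calQ$ be the bundle of nonzero holomorphic quadratic differentials over $\calT$. The following results are classical.

\begin{enumerate}
\item[(a)] For $X\in\calT$ and $\alpha\in\ML$ there is a unique differential $\varphi_X(\alpha)$ on $X$ with horizontal foliation $\alpha$, and it depends continuously on $(X,\alpha)$ \cite{HM}. Its norm is the extremal length $\Ext_X(\alpha)$. The Teichm\"uller distance is $\frac12\log\sup\Ext_X/\Ext_Y$ \cite{Ker}.
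\item[(b)] The horizontal and vertical foliations define a homeomorphism from $\calQ$ onto the open set of filling pairs. A pair $(\alpha,\lambda)$ fills if $i(\alpha,\gamma)+i(\lambda,\gamma)>0$ for all nonzero $\gamma\in\ML$. The norm of the corresponding differential is $i(\alpha,\lambda)$ \cite{GM}.
\item[(c)] For nonzero $\alpha,\lambda$ one has $i(\alpha,\lambda)^2\leq\Ext_X(\alpha)\Ext_X(\lambda)$. Equality holds exactly when $\lambda$ is a multiple of the vertical foliation of $\varphi_X(\alpha)$ \cite{GM}.
\end{enumerate}

These imply a criterion. Suppose that $J:=i(\alpha,\lambda)>0$ and
\begin{equation}\label{eq:criterion}
\Ext_X(\alpha)\leq J,\qquad i(\lambda,\gamma)^2\leq J\Ext_X(\gamma)\quad\text{for all }\gamma\in\ML.
\end{equation}
Then $\lambda$ is the vertical foliation of $\varphi_X(\alpha)$. Indeed, taking for $\gamma$ the vertical foliation of $\varphi_X(\lambda)$ gives $\Ext_X(\lambda)\leq J$. So equality holds in (c), and both extremal lengths equal $J$.

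Let $W$ be a hyperbolic surface with length function $\ell_W$, and let $M$ be a weighted multicurve. Grafting inserts a flat cylinder along each component of $M$, with height equal to the weight. It produces a projective structure $\Gr_MW$ on a Riemann surface $\gr_MW$. The map $\gr_M:\calT\to\calT$ is a homeomorphism \cite{Tan,SW}. If the weights lie in $2\pi\mathbb N$, then $\Gr_MW$ has the Fuchsian monodromy of $W$ \cite{Gol}.

Let $q(X,M)$ be the coordinate \eqref{eq:oper} of the projective structure $\Gr_M(\gr_M^{-1}X)$ on $X$. In our normalization, the main theorem of Dumas \cite{Du07} reads
$$\|4q(X,M)-\varphi_X(M)\|\leq C(X)\big(1+\|\varphi_X(M)\|^{1/2}\big).$$
Hence, for fixed $X$,
\begin{equation}\label{eq:dumas}
R_i^{-2}q(X,M_i)\to\tfrac14\varphi_X(\alpha)\qquad\text{if }R_i\to\infty\text{ and }M_i/R_i\to\alpha.
\end{equation}

We also use two standard inequalities for $X=\gr_MW$; compare \cite{Tan}:
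\begin{equation}\label{eq:graft}
\Ext_X(M)\leq\ell_W(M),\qquad\ell_W(\gamma)^2\leq\big(\ell_W(M)+4\pi(g-1)\big)\Ext_X(\gamma).
\end{equation}
The first follows from the moduli of the inserted cylinders. The second follows by testing extremal length with the grafted metric, which has area $\ell_W(M)+4\pi(g-1)$ and collapses onto $W$ by a $1$-Lipschitz map.

The first half of the next proof recovers the antipodal relation found by Dumas \cite{Du06}.

\begin{lemma}\label{lem:graft}
Let $(\alpha,\lambda)$ and $(\beta,\lambda)$ be the horizontal and vertical foliations of nonzero differentials on $X$ and on $Y$. Let $R_i\to\infty$, and let $M_i,N_i$ be weighted multicurves with $M_i/R_i\to\alpha$ and $N_i/R_i\to\beta$. If $X_i\to X$, then $\gr_{N_i}(\gr_{M_i}^{-1}X_i)\to Y$.
\end{lemma}

\begin{proof}
Put $W_i=\gr_{M_i}^{-1}X_i$ and $Y_i=\gr_{N_i}W_i$. Taking $\gamma=M_i$ in \eqref{eq:graft} gives
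$$0\leq\ell_{W_i}(M_i)-\Ext_{X_i}(M_i)\leq4\pi(g-1).$$
So $R_i^{-2}\ell_{W_i}(M_i)\to J:=\Ext_X(\alpha)>0$, and $W_i$ leaves every compact set. By \eqref{eq:graft} the functions $\ell_{W_i}/R_i$ are locally bounded on $\ML$. By Thurston's compactification, see \cite{Bon}, every subsequence has a further subsequence along which they converge locally uniformly to $i(\lambda',\cdot)$ for some $\lambda'\in\ML$. Then $i(\alpha,\lambda')=J$, and \eqref{eq:graft} gives \eqref{eq:criterion} for $(\alpha,\lambda')$ on $X$. Hence $\lambda'=\lambda$, and $\ell_{W_i}/R_i\to i(\lambda,\cdot)$.

Now put $J':=i(\beta,\lambda)$. Applying \eqref{eq:graft} to $Y_i$ gives
\begin{equation}\label{eq:Yi}
\Ext_{Y_i}(N_i/R_i)\leq J'+o(1),\qquad\big(\ell_{W_i}(\gamma)/R_i\big)^2\leq\big(J'+o(1)\big)\Ext_{Y_i}(\gamma).
\end{equation}
With (c), these imply
$$\big(2J'+o(1)\big)\Ext_{Y_i}(\gamma)\geq i(\beta,\gamma)^2+i(\lambda,\gamma)^2-o(1),$$
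uniformly on the compact set $\{\Ext_Y(\gamma)=1\}$. Since $(\beta,\lambda)$ fills, the right side has a positive lower bound for large $i$. By (a) the sequence $Y_i$ is bounded in $\calT$. By \eqref{eq:Yi}, each of its limit points satisfies \eqref{eq:criterion} for $(\beta,\lambda)$. By (b) each limit point equals $Y$.
\end{proof}

\section{The norm near a double zero}\label{app:norm}

The lack of smoothness of the norm at differentials with multiple zeros goes back to Royden \cite{Roy}; see also Rees \cite{Rees}. We need it in the following form, which applies to either orientation.

\begin{lemma}\label{lem:norm}
The norm is real analytic on $\calQ$ near every differential with only simple zeros. Every $X\in\calT$ carries a differential with one double zero and all other zeros simple. Near any such differential,
$$\|\varphi\|=A\,|t|^2\log\frac1{|t|}+H,$$
where $A>0$ and $H$ are real analytic, and $t$ is a holomorphic function which vanishes exactly at the differentials with a double zero.
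\end{lemma}

\begin{proof}
Let $p\in X$ be arbitrary if $g\geq3$, and a Weierstrass point if $g=2$. The linear system $|2K-2p|$ has no base points: it has degree at least $2g$ in the first case and equals $|K|$ in the second. By Bertini's theorem its general member is reduced and avoids $p$. This gives the required differential.

If $\varphi$ has simple zeros, the curve $y^2=\varphi$ is a smooth connected double cover. Let $a_j,b_j$ be the periods of $\sqrt\varphi$ over a symplectic basis of its homology. They are locally holomorphic functions of $\varphi$, and Riemann's bilinear relation gives
$$\|\varphi\|=\frac12\sum_j\im(\bar a_jb_j).$$
This proves the first assertion.

Near a differential with one double zero, Weierstrass preparation gives the local form $\varphi=(z^2-t)\,v(z)\,dz^2$ with $v\neq0$. Here $t$ is holomorphic on $\calQ$, and $dt\neq0$ because $|2K|$ has no base points. For $t=0$ the double cover has one node. It is irreducible, since simple zeros remain. So the vanishing cycle is nonseparating, and we take it as the first cycle of the basis. Expanding the square root on a small circle shows that $a_1$ is $t$ times a nowhere vanishing holomorphic function.

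By the Picard--Lefschetz formula, the functions $a_j$, the functions $b_j$ with $j\geq2$, and $b_1-\frac{a_1}{2\pi i}\log t$ are single-valued on $\{t\neq0\}$. They are bounded, so they extend holomorphically across $\{t=0\}$. The bilinear relation becomes
$$\|\varphi\|=\frac1{4\pi}|a_1|^2\log\frac1{|t|}+(\text{real analytic}).\qedhere$$
\end{proof}

\end{document}
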